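\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\su}{\mathrm{s}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\EA}{\mathrm{EA}}

\title{Exact exponents in trace distance for smoothing the max-relative entropy and for the quantum reverse Shannon theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exact exponent for smoothing the max-relative entropy in trace distance, on an arbitrary von Neumann algebra. It is given by the $\alpha$-$z$ R\'enyi divergences on the line $z=\alpha-\frac12$, in place of the sandwiched divergences that govern the purified distance.

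We then determine the reliability function of the quantum reverse Shannon theorem in diamond norm. It is given by an additive R\'enyi information of the channel, defined as a complex interpolation norm of a single Choi matrix. With non-signalling assistance, the formula holds for every finite-dimensional channel at every rate other than the zero-error threshold. With entanglement assistance, it holds up to a critical rate for every such channel, and there is no critical rate for classical-quantum channels.
\end{abstract}

\section{Introduction}

The smooth max-relative entropy \cite{Renner,Datta} measures how far a state $\rho$ must be moved before a given multiple of $\sigma$ dominates it. The size of the move is usually measured in trace distance or in purified distance. The two choices lead to the same first-order asymptotics. On the scale of large deviations they differ, and the Fuchs--van de Graaf inequalities compare their exponents only up to a factor of two. Hayashi found the trace-distance exponent for classical distributions \cite{Hayashi}. Li, Yao and Hayashi raised the quantum question for both distances and answered it for the purified distance, in terms of sandwiched R\'enyi divergences \cite{LYH}. Lin, Qiu and Zhang extended that answer to arbitrary von Neumann algebras and applied it to catalytic decoupling \cite{LQZ}. The trace-distance exponent has remained unknown, even for matrices.

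The operational counterpart of smoothing is channel simulation. By the quantum reverse Shannon theorem \cite{BDHSW,BCR}, shared entanglement and classical communication at any rate above the mutual information $I(\N)$ simulate $\N^{\ot n}$ with vanishing error in diamond norm. This norm measures the best advantage in distinguishing the simulation from the channel. For classical channels, Oufkir, Cao, Cheng and Berta determined how fast this error vanishes \cite{OCCB}. For quantum channels, exact exponents have been obtained in purified distance, where Uhlmann's theorem is available. Li and Yao treated general channels below a critical rate \cite{LY}, and Oufkir, Yao and Berta treated classical-quantum channels at all rates \cite{OYB}. In diamond norm, these results leave a gap of a factor of two.

Trace-distance exponents are better understood for prescribed random constructions. Cheng, Gao, Li and Qiu \cite{CGLQ} recently proved that the sandwiched R\'enyi bounds for random codebooks, random binning, convex splitting and Haar decoupling \cite{Dupuis,CG} are tight for these ensembles. The problems considered here optimize over all approximations and all protocols, and a different divergence appears.

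Our first result is the trace-distance smoothing exponent. Let $\rho$ be a normal state and $\sigma$ a normal positive functional on a von Neumann algebra. For $r\neq D_\infty(\rho\Vert\sigma)$, Theorem~\ref{thm:smoothing} gives
\[
\lim_{n\to\infty}-\frac1n\log\Delta^{\tr}(\rho^{\ot n}\Vert\sigma^{\ot n},nr)
=\sup_{s\ge0}s\bigl(r-D_{1+s,\frac12+s}(\rho\Vert\sigma)\bigr),
\]
where $D_{\alpha,z}$ is the $\alpha$-$z$ R\'enyi divergence \cite{AD}. We know of no earlier operational meaning for the line $z=\alpha-\frac12$.

Our second and main result is the diamond-norm reliability function of channel simulation. We introduce an additive quantity $I^\diamond_\alpha(\N)$, defined by a convex optimization over analytic functions that involves one copy of $\N$. Theorem~\ref{thm:main} shows that the optimal error at communication rate $r$ has exponent
\[
\sup_{s\ge0}s\bigl(r-I^\diamond_{1+s}(\N)\bigr).
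\]
With non-signalling assistance, this holds for every channel and there is no critical rate. With entanglement assistance, it holds for every channel up to a rate that is at least the critical rate of \cite{LY}, and there is no critical rate for classical-quantum channels. For a general channel with entanglement assistance above our critical rate, we obtain bounds but do not determine the exponent.

The proofs have three ingredients. First, the smoothing error is equal, up to universal constants, to the error in a linear approximation problem in a Banach couple. Second, the exponent of this error on tensor powers is computed by complex interpolation. Third, a rejection-sampling protocol for quantum inputs turns non-signalling simulations into entanglement-assisted ones. No pinching, de Finetti reduction or Haagerup reduction is needed. Interpolation was used for achievability bounds in \cite{Dupuis,CG}, and $K$-functionals for strong converse exponents in \cite{LiQZ}. The protocol builds on the rejection sampling of Jain, Radhakrishnan and Sen for classical inputs \cite{JRS}; see also the damped variant in \cite{KL} and the convex-split approach to quantum inputs in \cite{ADJ}.

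Section~\ref{sec:pre} collects definitions and known facts. Section~\ref{sec:smooth} proves the smoothing theorem, and Section~\ref{sec:sim} treats channel simulation. An interpolation lemma is proved in the appendix.

\section{Preliminaries}\label{sec:pre}

Logarithms are to base two, and $\exp$ is the natural exponential. Complex and negative powers of positive matrices are taken on their supports. For $s>0$ we use throughout the parameters
\[
p=1+2s,\qquad \theta=\frac{2s}{1+2s}=1-\frac1p .
\]
In a supremum over $s\ge0$, the term with $s=0$ is zero.

\subsection{Von Neumann algebras and R\'enyi divergences}

Let $\M$ be a von Neumann algebra. We identify normal functionals with their densities in the Haagerup space $L^1(\M)$; see \cite{Hiai}. The support of a positive $\rho$ is $\su(\rho)$. The normal states and subnormalized states form the sets $\mathcal S(\M)$ and $\mathcal S_\le(\M)$. For a matrix algebra, $L^p(\M)$ is the Schatten class.

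We use Douglas factorization in two forms. If $u\in L^2(\M)$ and $uu^*\le k\in L^1(\M)$, then $u=k^{1/2}x$ for a contraction $x\in\M$. If $0\le h\le g$ in $L^1(\M)$, then $h=g^{1/2}cg^{1/2}$ with $c\in\M$ and $0\le c\le\su(g)$.

The fidelity is $F(g,h)=\|g^{1/2}h^{1/2}\|_1$. Since $\|uw^*\|_1=F(u^*u,w^*w)$, Alberti's formula \cite{Alberti} reads
\begin{equation}\label{eq:alberti}
\|uw^*\|_1=\inf_L\|uLu^*\|_1^{1/2}\|wL^{-1}w^*\|_1^{1/2}
=\inf_L\tfrac12\bigl(\|uLu^*\|_1+\|wL^{-1}w^*\|_1\bigr)
\end{equation}
for $u,w\in L^2(\M)$. Here and below, $L$ ranges over the positive invertible elements of $\M$.

For $\alpha>1$ and $z\ge\frac12$, put $Q_{\alpha,z}(\rho\Vert\sigma)=\|y\|_{2z}^{2z}$ if
\[
\rho^{\alpha/2z}=\sigma^{(\alpha-1)/2z}y\quad\text{for some }y\in\su(\sigma)L^{2z}(\M),
\]
and $Q_{\alpha,z}(\rho\Vert\sigma)=\infty$ otherwise. Put $D_{\alpha,z}=\frac1{\alpha-1}\log Q_{\alpha,z}$. For $\max\{\alpha/2,\alpha-1\}\le z\le\alpha$, this divergence satisfies data processing \cite{Zhang,HJ}. It is also additive on tensor products in this range: see \cite{Kato} for finite values, while infinite values are covered by data processing.

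The choice $z=\alpha$ gives the sandwiched quantities $Q_\alpha$ and $D_\alpha$, and $D_\infty(\rho\Vert\sigma)=\log\inf\{\gamma:\rho\le\gamma\sigma\}$. The choice $z=\alpha-\frac12$ lies in the same range, and we denote the corresponding quantities by $Q^\tr_\alpha$ and $D^\tr_\alpha$. For matrices with $\su(\rho)\le\su(\sigma)$ and $\rho$ a state,
\begin{equation}\label{eq:sandwich}
Q^\tr_{1+s}(\rho\Vert\sigma)=\bigl\|\sigma^{-\theta/2}\rho^{1-\theta/2}\bigr\|_p^p,
\qquad
D_{1+s}\le D^\tr_{1+s}\le D_{1+2s}.
\end{equation}
The first inequality is the Araki--Lieb--Thirring inequality, and it is an equality for commuting matrices. The second is H\"older's inequality for the product $(\sigma^{-\theta/2}\rho^{1/2})\rho^{1/2p}$, and it is an equality for pure $\rho$.

The trace-distance smoothing quantity is
\[
\Delta^\tr(\rho\Vert\sigma,\lambda)=\inf\bigl\{\tfrac12\|\rho-\rho'\|_1:\ \rho'\in\mathcal S_\le(\M),\ \rho'\le2^\lambda\sigma\bigr\}.
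\]
Using the generalized trace distance instead changes it by at most a factor of two.

\subsection{Quantum channels and the diamond norm}

Channels act between finite-dimensional systems $A$ and $B$. We identify a linear map $\N$ with its Choi matrix $J=\sum_{ij}|i\rangle\langle j|\ot\N(|i\rangle\langle j|)$. In this context $\varphi$ denotes a state on $A$ and $\sigma$ a state on $B$, and we write $\varphi$ for $\varphi\ot\1$. The state $J_\varphi=\varphi^{1/2}J\varphi^{1/2}$ is the output of $\N$ on a purified input.

The diamond norm is multiplicative on tensor products and satisfies \cite{Watrous09,Watrous}
\begin{equation}\label{eq:diamond}
\|h\|_\diamond=\max_{\varphi_0,\varphi_1}\|\varphi_0^{1/2}h\varphi_1^{1/2}\|_1,
\qquad
\|h\|_\diamond=\|\Tr_Bh\|_\infty\quad\text{if }h\ge0 .
\end{equation}
For Choi matrices $J,J'$ of channels, the same references give
\begin{equation}\label{eq:watrous}
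\tfrac12\|J-J'\|_\diamond=\min\{\|d\|_\diamond:\ d\ge0,\ d\ge J-J'\}.
\end{equation}
Insert the last expression in \eqref{eq:alberti} into \eqref{eq:diamond}. It is affine in $(\varphi_0,\varphi_1)$ and convex in $L$. Sion's minimax theorem and a rescaling of $L$ therefore give the known formula
\begin{equation}\label{eq:factor}
\|uw^*\|_\diamond=\inf_L\|uLu^*\|_\diamond^{1/2}\|wL^{-1}w^*\|_\diamond^{1/2}.
\end{equation}

The sandwiched R\'enyi information and the max-information of $\N$ are
\[
I_\alpha(\N)=\inf_\sigma\sup_\varphi D_\alpha(J_\varphi\Vert\varphi\ot\sigma),
\qquad
I_\infty(\N)=\log\min\{\gamma:\ J\le\gamma\,\1\ot\sigma\text{ for some }\sigma\}.
\]
Both are additive \cite{GW,FWTB}, and $I_\alpha(\N)\to I(\N)$ as $\alpha\downarrow1$. The infimum and supremum can be exchanged \cite{GW}, and $s\mapsto sI_{1+s}(\N)$ is convex \cite{HT,LY}. Its right derivative at $s=1$ is the critical rate $R_{\mathrm{crit}}$ of \cite{LY}.

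\subsection{Complex interpolation}

A \emph{couple} $(Z,W)$ will mean two Banach spaces with a continuous inclusion $W\subseteq Z$. We write $\|x\|_{[\theta]}$ for the norm of Calder\'on's space $[Z,W]_\theta$, with value $\infty$ outside this space. In finite dimensions,
\begin{equation}\label{eq:interp}
\|x\|_{[\theta]}=\inf_{f(\theta)=x}\Bigl(\sup_{t\in\mathbb R}\|f(it)\|_Z\Bigr)^{1-\theta}\Bigl(\sup_{t\in\mathbb R}\|f(1+it)\|_W\Bigr)^{\theta},
\end{equation}
where $f$ is bounded and continuous on $0\le\operatorname{Re}z\le1$ and analytic inside. One may equivalently take the maximum of the two suprema. We use the bilinear interpolation, duality and reiteration theorems, in their isometric forms \cite[Chapter~4]{BL}.

For $x\in Z$ and $t>0$, define the approximation error
\[
\E(x,t)=\inf\{\|x-a\|_Z:\ \|a\|_W\le t\}.
\]
For $y\in Z^*$, put $|y|=\sup\{|y(a)|:\|a\|_W\le1\}$. By the Hahn--Banach theorem,
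\begin{equation}\label{eq:HB}
\E(x,t)=\sup_{\|y\|\le1}\bigl(|y(x)|-t|y|\bigr).
\end{equation}
The following lemma is a form of the standard comparison between real and complex interpolation. Its proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:interp}
Let $s>0$ and $x\in Z$.
\begin{enumerate}
\item[(i)] $\E(x,t)\le t^{-2s}\|x\|_{[\theta]}^p$ for all $t>0$.
\item[(ii)] Suppose that $\|x\|_Z\le1$, and that $\E(x,t)\le(t_0/t)^{2s'}$ for all $t>0$, where $s'>s$ and $t_0>0$. Then $\|x\|_{[\theta]}^p\le Ct_0^{2s}$, with $C$ depending only on $s$ and $s'$.
\end{enumerate}
\end{lemma}

\section{Trace-distance smoothing exponents in von Neumann algebras}\label{sec:smooth}

We first replace smoothing by a linear approximation problem. We then compute the exponent of that problem. Both steps are formulated so that they also apply to channels.

\subsection{A two-sided Datta--Renner type estimate}

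The Datta--Renner lemma \cite{DR} turns an approximate domination into a nearby dominated state, but loses a square root. The next lemma loses only constants. It replaces the order interval $0\le h'\le k$ by the set of elements $k^{1/2}xh^{1/2}$ with $\|x\|_\infty\le1$.

\begin{lemma}\label{lem:linear}
Let $\|\cdot\|$ be the norm of $L^1(\M)$, or the diamond norm when $\M=\mathcal B(A\ot B)$. Let $h,k\in L^1(\M)$ be positive.
\begin{enumerate}
\item[(i)] Suppose that $0\le h'\le k$ and $h+d_+=h'+d_-$ with $d_\pm\ge0$. Then there is a contraction $x\in\M$ such that
\[
\|h-k^{1/2}xh^{1/2}\|\le\|d_-\|+\|d_+\|^{1/2}\|d_-\|^{1/2}.
\]
\item[(ii)] Suppose that $x\in\M$ is a contraction and $\|h-k^{1/2}xh^{1/2}\|<\eps$. Then there is $h'$ with $0\le h'\le k$ and $\|h-h'\|\le4\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both norms are monotone on positive elements and satisfy the factorization formula, \eqref{eq:alberti} or \eqref{eq:factor}. We use nothing else about them.

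(i) Put $g=h+d_+$ and $e=\su(g)$. Write $h=g^{1/2}cg^{1/2}$ and $h'=g^{1/2}c'g^{1/2}$ with $0\le c,c'\le e$, and set
\[
a=g^{1/2}c'c\,g^{1/2}.
\]
We have $g^{1/2}c'^2g^{1/2}\le h'\le k$ and $g^{1/2}c^2g^{1/2}\le h$. Douglas factorization gives $a=k^{1/2}xh^{1/2}$ for a contraction $x$. Moreover,
\[
h-a=g^{1/2}(e-c')c\,g^{1/2}=d_--uw^*,\qquad u=g^{1/2}(e-c'),\quad w=g^{1/2}(e-c).
\]
Since $uu^*\le d_-$ and $ww^*\le d_+$, the factorization formula with $L=\1$ proves the claim.

(ii) Put $b=h^{1/2}-k^{1/2}x$, so that $\|bh^{1/2}\|<\eps$. After rescaling $L$ in the factorization formula, we obtain
\[
\|bLb^*\|\le\eps,\qquad\|h^{1/2}L^{-1}h^{1/2}\|\le\eps .
\]
Let $P=\1_{[1,\infty)}(L)$ and $h'=k^{1/2}xPx^*k^{1/2}$. Then $0\le h'\le k$, and
\[
h-h'=h^{1/2}(\1-P)h^{1/2}+bPh^{1/2}+h^{1/2}Pb^*-bPb^* .
\]
The first and last terms have norm at most $\eps$, because $\1-P\le L^{-1}$ and $P\le L$. Since $PLP\le L$, the factorization formula gives
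\[
\|bPh^{1/2}\|\le\|bPLPb^*\|^{1/2}\|h^{1/2}L^{-1}h^{1/2}\|^{1/2}\le\eps .
\]
The remaining term is bounded in the same way.
\end{proof}

\subsection{A large-deviation formula for Banach couples}

The next proposition takes the place of the Mosonyi--Ogawa formula used in \cite{LYH,LQZ}. It requires no differentiability of the function $\psi$.

\begin{proposition}\label{prop:LD}
For $n\ge1$, let $(Z_n,W_n)$ be a couple and let $x_n\in Z_n$ have norm one. Assume the following.
\begin{enumerate}
\item[(a)] For $y\in Z_m^*$ and $y'\in Z_n^*$, there is $y''\in Z_{m+n}^*$ with
\[
y''(x_{m+n})=y(x_m)y'(x_n),\qquad\|y''\|\le\|y\|\,\|y'\|,\qquad|y''|\le|y|\,|y'|.
\]
\item[(b)] For each $s>0$, there is $\psi(s)\in(-\infty,\infty]$ such that $\|x_n\|_{[\theta]}^p=2^{n\psi(s)}$ for all $n$.
\end{enumerate}
Put $\psi(0)=0$, $\E_n(r)=\E(x_n,2^{nr/2})$ and $r_\infty=\inf\{r:\E_n(r)=0\text{ for all }n\}$. Then, for every real $r\ne r_\infty$,
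\[
\lim_{n\to\infty}-\frac1n\log\E_n(r)=\sup_{s\ge0}\{sr-\psi(s)\}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a convex function.}
Let $\mathcal T$ be the set of pairs $(u,v)\in\mathbb R^2$ for which there are $n$ and $y\in Z_n^*$ with
\[
y(x_n)=1,\qquad\|y\|\le2^{nu},\qquad|y|\le2^{-nv/2}.
\]
Necessarily $u\ge0$. A norming functional $y_0$ for $x_1$ shows that $(0,v_0)\in\mathcal T$ for some $v_0$. By (a), $\mathcal T$ is closed under rational convex combinations. Hence
\[
\Lambda(r)=\inf\{u:\ (u,v)\in\mathcal T\text{ for some }v>r\}
\]
is nonnegative, nondecreasing and convex, and it vanishes for $r<v_0$.

\emph{Step 2: the limit equals $\Lambda$.}
Suppose that $\E_n(r)>\eta>0$. By \eqref{eq:HB}, some $y$ with $\|y\|\le1$ satisfies $|y(x_n)|>\eta+2^{nr/2}|y|$. Dividing $y$ by $y(x_n)$ shows that $\Lambda(r)\le-\frac1n\log\eta$. Thus
\begin{equation}\label{eq:alln}
\E_n(r)\le2^{-n\Lambda(r)}\qquad\text{for all }n\text{ and }r.
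\end{equation}
Conversely, let $y\in Z_m^*$ witness $(u,v)\in\mathcal T$ with $v>r$. Write $n=km+l$ with $0\le l<m$, and use (a) to multiply $k$ copies of $y$ and $l$ copies of $y_0$. The resulting functional $y_n$ satisfies
\[
y_n(x_n)=1,\qquad\|y_n\|\le2^{nu},\qquad2^{nr/2}|y_n|\longrightarrow0 .
\]
By \eqref{eq:HB}, $\E_n(r)\ge(1-o(1))2^{-nu}$. So the limit exists and equals $\Lambda(r)$ for every $r$. Together with \eqref{eq:alln}, this also shows that $r_\infty$ is the right endpoint of $\{\Lambda<\infty\}$.

\emph{Step 3: identification of $\Lambda$.}
Let $\Psi(r)=\sup_{s\ge0}\{sr-\psi(s)\}$. Lemma~\ref{lem:interp}(i) and (b) give $\Lambda\ge\Psi$. Away from $r_\infty$, the convex function $\Lambda$ is the supremum of its affine minorants. It suffices to show that each of them lies below $\Psi$.

Since $\Lambda$ vanishes near $-\infty$, a minorant is either a nonpositive constant or of the form $s'(r-c)$ with $s'>0$. The first case is clear. In the second case, \eqref{eq:alln} gives
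\[
\E(x_n,t)\le(2^{nc/2}/t)^{2s'}\qquad\text{for all }n\text{ and }t>0 .
\]
For $0<s<s'$, Lemma~\ref{lem:interp}(ii) and (b) yield $2^{n\psi(s)}\le C2^{nsc}$ with $C$ independent of $n$. Hence $\psi(s)\le sc$ and $\Psi(r)\ge s(r-c)$. Letting $s\uparrow s'$ finishes the proof.
\end{proof}

\subsection{Exact exponent of the smoothing quantity}

Given $\rho\in\mathcal S(\M)$ and a nonzero $\sigma\in\M_*^+$, consider the couple
\begin{equation}\label{eq:statecouple}
Z=L^1(\M),\qquad W=\sigma^{1/2}\M\rho^{1/2},\qquad\|a\|_W=\min\{\|x\|_\infty:\ a=\sigma^{1/2}x\rho^{1/2}\}.
\end{equation}

\begin{lemma}\label{lem:kosaki}
For this couple, $\|\rho\|_{[\theta]}^p=Q^\tr_{1+s}(\rho\Vert\sigma)$.
\end{lemma}

\begin{proof}
Kosaki's theorem \cite[Theorem~9.1]{Kosaki} states that, for a faithful normal positive functional $\omega$ on a von Neumann algebra $\mathcal R$,
\[
[L^1(\mathcal R),\omega^{1/2}\mathcal R\omega^{1/2}]_\theta=\omega^{\theta/2}L^p(\mathcal R)\omega^{\theta/2},
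\qquad\|\omega^{\theta/2}y\omega^{\theta/2}\|_{[\theta]}=\|y\|_p .
\]
Apply it to $\omega=\sigma\oplus\rho$ and $\mathcal R=\su(\omega)(\M\ot M_2)\su(\omega)$. Projection onto the $(1,2)$ corner is contractive on both endpoint spaces. The map $h\mapsto\su(\sigma)h\,\su(\rho)$ is likewise a contractive projection on $Z$ that fixes $W$. Consequently $[Z,W]_\theta$ consists of the elements $\sigma^{\theta/2}y\rho^{\theta/2}$ with $y\in\su(\sigma)L^p(\M)\su(\rho)$, and such an element has norm $\|y\|_p$.

For these $y$, the equation $\rho=\sigma^{\theta/2}y\rho^{\theta/2}$ is equivalent to $\rho^{1-\theta/2}=\sigma^{\theta/2}y$. Every solution $y\in\su(\sigma)L^p(\M)$ of the latter equation satisfies $y=y\,\su(\rho)$. This is the equation defining $Q_{1+s,\frac12+s}$.
\end{proof}

\begin{theorem}\label{thm:smoothing}
Let $\M$ be a von Neumann algebra, $\rho\in\mathcal S(\M)$ and $0\ne\sigma\in\M_*^+$. For every real $r\ne D_\infty(\rho\Vert\sigma)$,
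\[
\lim_{n\to\infty}-\frac1n\log\Delta^\tr(\rho^{\ot n}\Vert\sigma^{\ot n},nr)
=\sup_{s\ge0}s\bigl(r-D^\tr_{1+s}(\rho\Vert\sigma)\bigr).
\]
Moreover, $\Delta^\tr(\rho\Vert\sigma,\lambda)\le4\cdot2^{-s(\lambda-D^\tr_{1+s}(\rho\Vert\sigma))}$ for all $s>0$ and $\lambda\in\mathbb R$.
\end{theorem}

\begin{proof}
We claim that, for the couple \eqref{eq:statecouple},
\begin{equation}\label{eq:stateequiv}
\tfrac14\Delta^\tr(\rho\Vert\sigma,\lambda)\le\E(\rho,2^{\lambda/2})\le3\Delta^\tr(\rho\Vert\sigma,\lambda).
\end{equation}
For the upper bound, apply Lemma~\ref{lem:linear}(i) with $h=\rho$, $k=2^\lambda\sigma$ and the Jordan decomposition $\rho'-\rho=d_+-d_-$. Its right side is at most $\frac32\|\rho-\rho'\|_1$. For the lower bound, take $h'$ from Lemma~\ref{lem:linear}(ii) and put $\rho'=h'/\max\{1,\|h'\|_1\}$. Then $\rho'$ is admissible and $\|\rho-\rho'\|_1\le8\eps$. This proves \eqref{eq:stateequiv}. The one-shot bound now follows from Lemmas~\ref{lem:interp}(i) and~\ref{lem:kosaki}.

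Let $(Z_n,W_n)$ be the couple of $(\rho^{\ot n},\sigma^{\ot n})$, and let $x_n=\rho^{\ot n}$. For $y\in\M=Z^*$, formula \eqref{eq:alberti} gives
\[
|y|=\|\rho^{1/2}y\sigma^{1/2}\|_1=\inf_L\rho(L)^{1/2}\sigma(y^*L^{-1}y)^{1/2}.
\]
The same formula holds for each $n$. Restricting to tensor products of operators $L$ verifies hypothesis (a) of Proposition~\ref{prop:LD} with $y''=y\ot y'$. Hypothesis (b) holds with $\psi(s)=sD^\tr_{1+s}(\rho\Vert\sigma)$, by Lemma~\ref{lem:kosaki} and additivity. Finally, \eqref{eq:stateequiv} shows that $\E_n(r)=0$ exactly when $\rho^{\ot n}\le2^{nr}\sigma^{\ot n}$. Thus $r_\infty=D_\infty(\rho\Vert\sigma)$, and the theorem follows from Proposition~\ref{prop:LD} and \eqref{eq:stateequiv}.
\end{proof}

\begin{remark}
The purified-distance exponent is $\frac12\sup_ss(r-D_{1+s}(\rho\Vert\sigma))$ \cite{LYH,LQZ}. By the equality cases in \eqref{eq:sandwich}, the trace-distance exponent for matrices is equal to it when $\rho$ is pure, and is twice as large when $\rho$ and $\sigma$ commute. So both ends of the range allowed by the Fuchs--van de Graaf inequalities occur.
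\end{remark}

\section{Quantum channel simulation in diamond norm}\label{sec:sim}

A simulation with $M$ messages consists of an operation by the sender, the transmission of one of $M$ classical messages, and an operation by the receiver. Its error is $\frac12\|J-J'\|_\diamond$, where $J'$ is the Choi matrix of the resulting channel. Let $\eps^\EA(\N,M)$ be the infimum of the error when the parties share arbitrary entanglement. Let $\eps^\NS(\N,M)$ be the infimum when they share an arbitrary non-signalling box. Then $\eps^\NS\le\eps^\EA$, and \cite{DW,FWTB}
\begin{equation}\label{eq:NS}
\eps^\NS(\N,M)=\min\bigl\{\tfrac12\|J-J'\|_\diamond:\ J'\ge0,\ \Tr_BJ'=\1,\ J'\le M\,\1\ot\sigma\text{ for some }\sigma\bigr\}.
\end{equation}
Indeed, replacing the message by a uniform guess produces a constant channel, which dominates $J'/M$. Conversely, for $M\ge2$, a box can give the sender a uniform label. It applies $J'$ if the receiver enters that label, and $(M\1\ot\sigma-J')/(M-1)$ otherwise. We use \eqref{eq:NS} to define $\eps^\NS$ for all real $M\ge1$.

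To the channel $\N$ we attach a couple in which both spaces are $\mathcal B(A\ot B)J^{1/2}$ as vector spaces. The norm of $Z$ is the diamond norm. The unit ball of $W$ is
\begin{equation}\label{eq:ball}
\bigcup_\sigma\mathcal K_\sigma,\qquad
\mathcal K_\sigma=\{(\1\ot\sigma)^{1/2}xJ^{1/2}:\|x\|_\infty\le1\}
=\left\{a:\begin{pmatrix}\1\ot\sigma&a\\a^*&J\end{pmatrix}\ge0\right\}.
\end{equation}
The last description shows that this union is convex. Both norms are therefore given by semidefinite programs. We define the \emph{diamond R\'enyi information} by
\[
I^\diamond_{1+s}(\N)=\frac{1+2s}{s}\log\|J\|_{[\theta]},\qquad s>0,
\]
and put
\[
E(r)=\sup_{s\ge0}s\bigl(r-I^\diamond_{1+s}(\N)\bigr).
\]

\begin{theorem}\label{thm:main}
Let $\N$ be a channel between finite-dimensional systems. Let $r>0$ with $r\ne I_\infty(\N)$, and put $M_n=\lfloor2^{nr}\rfloor$.
\begin{enumerate}
\item[(i)] With non-signalling assistance,
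\[
\lim_{n\to\infty}-\frac1n\log\eps^\NS(\N^{\ot n},M_n)=E(r).
\]
\item[(ii)] With entanglement assistance, every limit point of $-\frac1n\log\eps^\EA(\N^{\ot n},M_n)$ lies between
\[
\min\Bigl\{E(r),\ \max_{0\le s\le1}s\bigl(r-I_{1+s}(\N)\bigr)\Bigr\}\quad\text{and}\quad E(r).
\]
The rate $R^\sharp=\max\{r':E(r')\le r'-I_2(\N)\}$ satisfies $R^\sharp\ge R_{\mathrm{crit}}$, and for $r\le R^\sharp$,
\begin{equation}\label{eq:EAexact}
\lim_{n\to\infty}-\frac1n\log\eps^\EA(\N^{\ot n},M_n)=E(r).
\end{equation}
\item[(iii)] If $\N$ is classical-quantum, with output states $\rho_x$, then \eqref{eq:EAexact} holds without the restriction $r\le R^\sharp$, and
\[
I^\diamond_\alpha(\N)=\inf_\sigma\max_xD_{\alpha,\alpha-\frac12}(\rho_x\Vert\sigma).
\]
\end{enumerate}
\end{theorem}

For classical channels, part (iii) recovers the error exponent of \cite{OCCB}. Proposition~\ref{prop:compare} below implies that $E(r)>0$ exactly when $r>I(\N)$.

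\subsection{The diamond R\'enyi information}

\begin{proposition}\label{prop:additive}
For all channels $\N_1,\N_2$ and all $\alpha>1$,
\[
I^\diamond_\alpha(\N_1\ot\N_2)=I^\diamond_\alpha(\N_1)+I^\diamond_\alpha(\N_2).
\]
Moreover, functionals on the two couples satisfy $\|y_1\ot y_2\|\le\|y_1\|\,\|y_2\|$ and $|y_1\ot y_2|\le|y_1|\,|y_2|$.
\end{proposition}

\begin{proof}
The vector space of the couple of $\N_1\ot\N_2$ is the tensor product of the two individual spaces. The map $(a_1,a_2)\mapsto a_1\ot a_2$ is contractive for the diamond norms, and by \eqref{eq:ball} also for the $W$-norms. Bilinear interpolation gives the inequality ``$\le$''.

Extend a functional on $Z$ to all matrices without increasing its norm, and write it as $a\mapsto\Tr ya$. By \eqref{eq:diamond}, the dual unit ball of the diamond norm is the convex hull of the matrices $\varphi_1^{1/2}T\varphi_0^{1/2}$ with $\|T\|_\infty\le1$. This family is closed under tensor products, which proves the first inequality for functionals. Next, \eqref{eq:alberti} and the minimax theorem give
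\[
|y|=\max_\sigma\|J^{1/2}y(\1\ot\sigma)^{1/2}\|_1=\inf_L\bigl(\Tr[y^*JyL]\bigr)^{1/2}\|\Tr_AL^{-1}\|_\infty^{1/2}.
\]
Tensor products of operators $L$ prove the second inequality.

By the duality theorem, the dual of the interpolated norm is the interpolation of the two dual norms. Bilinear interpolation therefore shows that the tensor product is contractive for it as well. Evaluating the product of norming functionals for $J_1$ and $J_2$ on $J_1\ot J_2$ gives the inequality ``$\ge$''.
\end{proof}

We next compare $I^\diamond_\alpha$ with the direct channel version of the divergence in Theorem~\ref{thm:smoothing},
\[
I^\tr_\alpha(\N)=\inf_\sigma\sup_\varphi D^\tr_\alpha(J_\varphi\Vert\varphi\ot\sigma).
\]
Such one-copy quantities need not be additive, as the Petz information shows \cite{CB}. The interpolation norm computes the regularization.

\begin{proposition}\label{prop:compare}
For $\alpha>1$,
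\begin{equation}\label{eq:chain}
I_\alpha(\N)\le I^\tr_\alpha(\N)\le I^\diamond_\alpha(\N)=\lim_{n\to\infty}\frac1nI^\tr_\alpha(\N^{\ot n})\le I_{2\alpha-1}(\N).
\end{equation}
If $\N$ is classical-quantum, then $I^\diamond_\alpha(\N)=\inf_\sigma\max_xD^\tr_\alpha(\rho_x\Vert\sigma)$. If $\N$ is covariant under a compact group acting irreducibly on $A$, then
\[
I^\diamond_\alpha(\N)=\inf_\sigma D^\tr_\alpha(J_\pi\Vert\pi\ot\sigma),\qquad\pi=\1/\dim A .
\]
\end{proposition}

\begin{proof}
Write $\alpha=1+s$.

\emph{Step 1: $I^\tr_\alpha\le I^\diamond_\alpha$.}
We use analytic factorization, as in the theory of vector-valued noncommutative $L^p$-spaces \cite{Pisier}. Let $c>\|J\|_{[\theta]}$. Choose $f$ as in \eqref{eq:interp} with $f(\theta)=J$ and both boundary suprema smaller than $c$. Then
\[
f(1+it)=(\1\ot\sigma_t)^{1/2}x_tJ^{1/2},\qquad\|x_t\|_\infty<c,
\]
for suitable states $\sigma_t$. Mixing in a small fixed multiple of the identity, we may assume that the $\sigma_t$ are uniformly bounded below. The inequality $\|(\1\ot\sigma)^{-1/2}f(1+it)J^{-1/2}\|_\infty<c$ is open in $t$ for invertible $\sigma$. So we may also take $t\mapsto\sigma_t$ piecewise constant.

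The Wiener--Masani theorem \cite{WM} states that a measurable matrix function on the circle, bounded above and below by positive constants, has the form $GG^*$ with $G$ and $G^{-1}$ bounded and analytic in the disc. Transferred to the strip, it gives such a $G$ with
\[
G(it)G(it)^*=\1,\qquad G(1+it)G(1+it)^*=\sigma_t\qquad\text{for almost every }t .
\]
Interpolation of Schatten norms yields $\|G(\theta)\|_{2/\theta}\le1$. Thus $G(\theta)=\omega^{\theta/2}U$, where $U$ is unitary, $\omega>0$ and $\Tr\omega\le1$. For a state $\varphi$, put
\[
g(z)=\bigl(\varphi^{(1-z)/2}\ot G(z)^{-1}\bigr)f(z)\,\varphi^{1/2}J_\varphi^{-z/2}.
\]
By \eqref{eq:diamond}, $\|g(it)\|_1\le c$. Also $\|g(1+it)\|_\infty\le c$, because $G(1+it)^{-1}\sigma_t^{1/2}$ is unitary and $J^{1/2}\varphi^{1/2}J_\varphi^{-1/2}$ is a partial isometry. Hence
\[
Q^\tr_{1+s}(J_\varphi\Vert\varphi\ot\omega)=\|g(\theta)\|_p^p\le c^p .
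\]
The matrix $\omega$ does not depend on $\varphi$, and normalizing it cannot increase the left side. This proves the inequality.

\emph{Step 2: regularization.}
Fix $\sigma$ and $t>0$. The quantity $\|\varphi_0^{1/2}(J-a)\varphi_1^{1/2}\|_1$ is convex in $a$. By \eqref{eq:alberti}, it is concave in $(\varphi_0,\varphi_1)$. We may therefore exchange the minimum over $a\in t\mathcal K_\sigma$ with the maximum over $(\varphi_0,\varphi_1)$. The state $\varphi=(\varphi_0+\varphi_1)/2$ satisfies $\varphi_0,\varphi_1\le2\varphi$, so
\[
\E(J,t)\le2\sup_\varphi\min_{a\in t\mathcal K_\sigma}\|J_\varphi-\varphi^{1/2}a\varphi^{1/2}\|_1 .
\]
Since $J^{1/2}\varphi^{1/2}=UJ_\varphi^{1/2}$ for a unitary $U$, the set $\varphi^{1/2}\mathcal K_\sigma\varphi^{1/2}$ is the unit ball of $W$ in the couple \eqref{eq:statecouple} of the pair $(J_\varphi,\varphi\ot\sigma)$. Lemmas~\ref{lem:interp}(i) and~\ref{lem:kosaki}, followed by optimization over $\sigma$, give
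\[
\E(J,t)\le2t^{-2s}\,2^{sI^\tr_{1+s}(\N)} .
\]
Apply this to $\N^{\ot n}$. For $0<s_0<s$, Lemma~\ref{lem:interp}(ii) and Proposition~\ref{prop:additive} give a constant $C$, independent of $n$, with
\[
nI^\diamond_{1+s_0}(\N)-C\le I^\tr_{1+s}(\N^{\ot n})\le nI^\diamond_{1+s}(\N).
\]
The second inequality is Step~1. By reiteration, $\theta\mapsto\log\|J\|_{[\theta]}$ is convex, and hence continuous on $(0,1)$. Letting $n\to\infty$ and then $s_0\uparrow s$ proves the limit formula. The outer inequalities in \eqref{eq:chain} follow from \eqref{eq:sandwich} and the additivity of the sandwiched information.

\emph{Step 3: the two special classes.}
The lower bounds follow from Step~1, with $\varphi=|x\rangle\langle x|$ or $\varphi=\pi$. For the upper bounds, take $\sigma$ with $\su(J)\le\su(\1\ot\sigma)$. In the covariant case we may take $\sigma$ invariant, by data processing under the group average. Let $v|y|$ be the polar decomposition of $y=(\1\ot\sigma)^{-\theta/2}J^{1-\theta/2}$, and set
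\[
f(z)=(\1\ot\sigma)^{z/2}\,v\,|y|^{p(1-z)}J^{z/2}.
\]
Then $f(\theta)=J$ and $\|f(1+it)\|_W\le1$. By \eqref{eq:factor},
\[
\|f(it)\|_\diamond\le\bigl\|\Tr_B|f(it)^*|\bigr\|_\infty^{1/2}\bigl\|\Tr_B|f(it)|\bigr\|_\infty^{1/2}.
\]
In the classical-quantum case, both partial traces are diagonal with entries $Q^\tr_\alpha(\rho_x\Vert\sigma)$. In the covariant case, Schur's lemma shows that both are the scalar $\|y\|_p^p/\dim A=Q^\tr_\alpha(J_\pi\Vert\pi\ot\sigma)$. Formula \eqref{eq:interp} completes the proof.
\end{proof}

\subsection{Rejection sampling with a quantum input}

When the input is quantum, each rejected trial disturbs it. We choose the rejection operator so that the amplitude for leaving the shared state unchanged is nearly a scalar. The resulting error is linear in the collision quantity $Q_2$. A bound through the purified distance would give its square root.

\begin{lemma}\label{lem:rejection}
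Let $\N'$ be a channel with $J'\le M\,\1\ot\sigma$, and let $q=\sup_\varphi Q_2(J'_\varphi\Vert\varphi\ot\sigma)$. For every integer $m\ge1$,
\[
\eps^\EA(\N',m)\le\exp\Bigl(-\frac m{2M}\Bigr)+\frac qM .
\]
If $\N'$ is classical-quantum, the term $q/M$ can be omitted.
\end{lemma}

\begin{proof}
Note that $M\ge1$ and $q\le M$. Put $\delta=1/(2M)$ and $\kappa=\delta^2q/(2(1-\delta)^2)$. Both are at most $\frac12$.

\emph{Step 1: the acceptance operator.}
Restrict $B$ to the support of $\sigma$, and work in an eigenbasis of $\sigma$. Let $\xi=\sum_b\sqrt{\sigma_b}\,|b\rangle|b\rangle\in\bar B\ot B$, and let $V:A\to C\ot B$ be a Stinespring isometry of $\N'$. Define $K:A\ot\bar B\to C$ by $K(\zeta\ot|b\rangle)=\sigma_b^{-1/2}\langle b|V\zeta$. Then
\[
(K\ot\1_B)(\zeta\ot\xi)=V\zeta,\qquad
X:=K^*K=\bigl[(\1\ot\sigma)^{-1/2}J'(\1\ot\sigma)^{-1/2}\bigr]^{\mathsf T}.
\]
For an operator $Y$ on $A\ot\bar B$, write $\mathbb EY=\langle\xi|Y\ot\1_B|\xi\rangle$, an operator on $A$. We have $0\le X\le M$ and $\mathbb EX=\1$.

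\emph{Step 2: the rejection operator.}
We claim that there is an operator $T$ on $A\ot\bar B$ with
\begin{equation}\label{eq:T}
T^*T\le\1-\delta X,\qquad\mathbb ET=\sqrt{1-\delta}\,H,\qquad(1-\kappa)\1\le H\le\1 .
\end{equation}
Fix $\varphi$, and put $\tau=\varphi\ot\sigma$ and $\omega=\tau^{1/2}(\1-\delta X)\tau^{1/2}/(1-\delta)$. Then $\omega$ is a state. The matrix $\tau^{1/2}X\tau^{1/2}$ is the transpose of $J'_{\varphi^{\mathsf T}}$, so $\Tr[\tau^{1/2}X\tau^{1/2}X]\le q$. Expanding the square gives
\[
Q_2(\omega\Vert\tau)\le\frac{1-2\delta+\delta^2q}{(1-\delta)^2}\le1+2\kappa .
\]
Monotonicity of the sandwiched divergence in its order gives $-2\log F\le D_2$, and so $F(\omega,\tau)\ge(1+2\kappa)^{-1/2}\ge1-\kappa$. Therefore
\[
\max_{T^*T\le\1-\delta X}\operatorname{Re}\Tr[\varphi\,\mathbb ET]
=\|(\1-\delta X)^{1/2}\tau\|_1=\sqrt{1-\delta}\,F(\omega,\tau)\ge\sqrt{1-\delta}\,(1-\kappa).
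\]
The admissible operators $T$ form a compact convex set, and the objective is affine in each of $T$ and $\varphi$. By the minimax theorem, a single $T$ satisfies $\operatorname{Re}\mathbb ET\ge\sqrt{1-\delta}\,(1-\kappa)\1$. All singular values of $\mathbb ET$ then obey the same lower bound. Multiplying $T$ on the left by a unitary on $A$ makes $\mathbb ET$ positive and leaves $T^*T$ unchanged. Finally, $(\mathbb ET)^*\,\mathbb ET\le\mathbb E(T^*T)\le(1-\delta)\1$. This proves \eqref{eq:T}.

\emph{Step 3: the protocol.}
The parties share $m$ copies of $\xi$. In round $j$, the sender applies to $A\bar B_j$ the instrument with Kraus operators
\[
\sqrt\delta\,K\ \ \text{(accept)},\qquad T\ \ \text{(continue)},\qquad(\1-\delta X-T^*T)^{1/2}\ \ \text{(abort)}.
\]
She sends the number of the accepting round, or $1$ if no round accepts. The receiver outputs the register $B_j$ named in the message.

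Let $\Gamma$ be the completely positive map on $A$ induced by the outcome ``continue'' when $\bar B_jB_j$ is discarded. Acceptance in round $j+1$ contributes the map $\delta\,\N'\circ\Gamma^j$. One Kraus operator of $\Gamma$ is $\mathbb ET$. The simulated channel is therefore $\N'\circ\Theta+\mathcal R$, where $\mathcal R$ is completely positive and
\[
\Theta(\cdot)=\sum_{j=0}^{m-1}\delta(1-\delta)^jH^j(\cdot)H^j .
\]
Trace preservation gives $\mathcal R^*(\1)=\1-\Theta^*(\1)$, so $\|\mathcal R\|_\diamond\le\|\Theta-\mathrm{id}\|_\diamond$. Since $\|H^j-\1\|_\infty\le j\kappa$, the error is at most
\[
\|\Theta-\mathrm{id}\|_\diamond\le(1-\delta)^m+2\kappa\sum_{j\ge0}j\delta(1-\delta)^j
=(1-\delta)^m+\frac{\delta q}{1-\delta}\le\exp(-\delta m)+2\delta q .
\]

If $\N'$ is classical-quantum, the sender first measures the input and then uses $T=(\1-\delta X)^{1/2}$. Now $X$ is block diagonal and $\Gamma(|x\rangle\langle x|)=(1-\delta)|x\rangle\langle x|$. The protocol implements $\N'$ exactly unless no round accepts, which has probability $(1-\delta)^m$.
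\end{proof}

We shall apply this lemma to a channel that attains the minimum in \eqref{eq:NS}. Its collision quantity is controlled by the next estimate.

\begin{lemma}\label{lem:collision}
Let $\rho,\rho',\tau$ be states on a finite-dimensional system, with $\rho'\le M\tau$ and $\frac12\|\rho-\rho'\|_1\le\eps$. For $0<s\le1$,
\[
Q_2(\rho'\Vert\tau)\le2M\eps+M^{1-s}Q_{1+s}(\rho\Vert\tau).
\]
\end{lemma}

\begin{proof}
We may assume that the right side is finite and restrict to the support of $\tau$. Put $Y=\tau^{-1/2}\rho'\tau^{-1/2}$ and $q=Q_2(\rho'\Vert\tau)$. Then $0\le Y\le M$, and
\[
q=\Tr\rho'Y\le M\eps+\Tr\rho Y .
\]
Let $k=(1+s)/s\ge2$. Interpolating the weighted norms of $Y$ between the exponents $2$ and $\infty$ \cite{Kosaki} gives
\[
\|\tau^{1/2k}Y\tau^{1/2k}\|_k^k\le\|Y\|_\infty^{k-2}\|\tau^{1/4}Y\tau^{1/4}\|_2^2\le M^{k-2}q .
\]
By the inequalities of H\"older and Young,
\[
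\Tr\rho Y\le Q_{1+s}(\rho\Vert\tau)^{\frac1{1+s}}(M^{k-2}q)^{\frac1k}
\le\frac{M^{1-s}Q_{1+s}(\rho\Vert\tau)+sq}{1+s}.
\]
Rearranging, and using $1+s\le2$, proves the lemma.
\end{proof}

\begin{proposition}\label{prop:rounding}
For every channel $\N$, real $M\ge1$, integer $m\ge1$ and $0<s\le1$,
\[
\eps^\EA(\N,m)\le3\,\eps^\NS(\N,M)+M^{-s}2^{sI_{1+s}(\N)}+\exp\Bigl(-\frac m{4M}\Bigr).
\]
If $\N$ is classical-quantum, then $\eps^\EA(\N,m)\le\eps^\NS(\N,M)+\exp(-m/(2M))$.
\end{proposition}

\begin{proof}
Let $J'$ and $\sigma_1$ attain $\eps=\eps^\NS(\N,M)$ in \eqref{eq:NS}. For any state $\sigma_2$, put $\sigma=(\sigma_1+\sigma_2)/2$. Then $J'\le2M\,\1\ot\sigma$. Since $Q_{1+s}$ is decreasing in its second argument,
\[
Q_{1+s}(J_\varphi\Vert\varphi\ot\sigma)\le2^sQ_{1+s}(J_\varphi\Vert\varphi\ot\sigma_2).
\]
Lemma~\ref{lem:collision}, with $2M$ in place of $M$, gives
\[
\frac1{2M}\sup_\varphi Q_2(J'_\varphi\Vert\varphi\ot\sigma)\le2\eps+M^{-s}\sup_\varphi Q_{1+s}(J_\varphi\Vert\varphi\ot\sigma_2).
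\]
Apply Lemma~\ref{lem:rejection} with $2M$, use the triangle inequality, and optimize over $\sigma_2$. This proves the first bound.

If $\N$ is classical-quantum, dephasing the input of $J'$ preserves the constraints in \eqref{eq:NS} and does not increase the error. We may thus take $J'$ classical-quantum and use the last assertion of Lemma~\ref{lem:rejection}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proposition}\label{prop:oneshot}
For every channel $\N$ and every real $M\ge1$,
\[
\tfrac18\,\eps^\NS(\N,M+1)\le\E(J,\sqrt M)\le2\,\eps^\NS(\N,M).
\]
\end{proposition}

\begin{proof}
Let $J'$ and $\sigma$ attain \eqref{eq:NS}. Let $d_-$ attain \eqref{eq:watrous}, and put $d_+=d_--J+J'\ge0$. The matrices $d_\pm$ have the same partial trace, so both have diamond norm $\eps^\NS(\N,M)$. Lemma~\ref{lem:linear}(i) with $h=J$ and $k=M\1\ot\sigma$ proves the upper bound.

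Now let $\eta>4\,\E(J,\sqrt M)$. Lemma~\ref{lem:linear}(ii) gives $\sigma$ and $h'$ with $0\le h'\le M\1\ot\sigma$ and $\|J-h'\|_\diamond\le\eta$. In particular, $\|\Tr_Bh'-\1\|_\infty\le\eta$. Put
\[
h''=\frac{h'}{1+\eta},\qquad R=\1-\Tr_Bh'',\qquad J'=h''+R\ot\sigma .
\]
Then $0\le R\le\min\{1,2\eta\}\1$ and $\|J-h''\|_\diamond\le2\eta$. So $J'$ is the Choi matrix of a channel, $J'\le(M+1)\1\ot\sigma$, and $\frac12\|J-J'\|_\diamond\le2\eta$. This proves the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $E$ is convex, nondecreasing and lower semicontinuous, and hence left-continuous. Below, $r'$ denotes a rate with $0<r'<r$ and $r'\ne I_\infty(\N)$.

(i) Let $(Z_n,W_n)$ be the couple of $\N^{\ot n}$, and let $x_n=J^{\ot n}$. By Proposition~\ref{prop:additive}, the hypotheses of Proposition~\ref{prop:LD} hold with $\psi(s)=sI^\diamond_{1+s}(\N)$. By \eqref{eq:ball}, $J\in t\mathcal K_\sigma$ exactly when $J\le t^2\1\ot\sigma$. The additivity of $I_\infty$ therefore gives $r_\infty=I_\infty(\N)$. For large $n$, Proposition~\ref{prop:oneshot} yields
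\[
\tfrac12\E_n(r)\le\eps^\NS(\N^{\ot n},M_n)\le8\,\E_n(r').
\]
By Proposition~\ref{prop:LD}, the two sides have exponents $E(r)$ and $E(r')$. Let $r'\uparrow r$.

(ii) The upper bound follows from (i), since $\eps^\EA\ge\eps^\NS$. For the lower bound, apply Proposition~\ref{prop:rounding} to $\N^{\ot n}$ with $m=M_n$ and $M=2^{nr'}$. The last term there decays faster than any exponential in $n$. By (i) and the additivity of $I_{1+s}$,
\[
\liminf_{n\to\infty}-\frac1n\log\eps^\EA(\N^{\ot n},M_n)\ge\min\bigl\{E(r'),\,s\bigl(r'-I_{1+s}(\N)\bigr)\bigr\},\qquad0<s\le1 .
\]
Let $r'\uparrow r$ and optimize over $s$. The value for $s=0$ is trivial.

It remains to see when the bounds agree. Put $E_1(r)=\max_{0\le s\le1}s(r-I_{1+s}(\N))$. For $r\le R_{\mathrm{crit}}$, inequality \eqref{eq:chain} and the convexity of $sI_{1+s}(\N)$ give
\[
E(r)\le\sup_{s\ge0}s\bigl(r-I_{1+s}(\N)\bigr)=E_1(r).
\]
For $r\ge R_{\mathrm{crit}}$, we have $E_1(r)=r-I_2(\N)$. The set on which $E(r)\le r-I_2(\N)$ is a closed interval that contains $R_{\mathrm{crit}}$. It is bounded above, because \eqref{eq:chain} gives $E(r)=\infty$ for $r>I_\infty(\N)$. Hence $R^\sharp$ is well defined, $R^\sharp\ge R_{\mathrm{crit}}$, and $E(r)\le E_1(r)$ for every $r\le R^\sharp$. This proves \eqref{eq:EAexact}.

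(iii) Use the second bound of Proposition~\ref{prop:rounding} in the preceding argument. It gives the lower bound $E(r')$ at every rate, and we let $r'\uparrow r$. The formula for $I^\diamond_\alpha(\N)$ is part of Proposition~\ref{prop:compare}.
\end{proof}

\begin{remark}
Oufkir, Yao and Berta conjectured that quantum channel simulation has no critical rate in purified distance \cite{OYB}. Theorem~\ref{thm:main} proves the diamond-norm analogue for non-signalling assistance. We do not know whether \eqref{eq:EAexact} holds for every channel when $r>R^\sharp$.
\end{remark}

\appendix
\section{The interpolation lemma}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:interp}]
(i) Let $c>\|x\|_{[\theta]}$, and choose a function $f$ in Calder\'on's class with $f(\theta)=x$ and both boundary norms at most $c$. For $\mu>0$, write the Poisson integral of $\mu^{z-\theta}f(z)$ at $z=\theta$ as the sum of the integrals over the two boundary lines. This gives
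\[
x=b+a,\qquad\|b\|_Z\le c\mu^{-\theta},\qquad\|a\|_W\le c\mu^{1-\theta}.
\]
Choose $\mu^{1-\theta}=t/c$. Since $\theta/(1-\theta)=2s$, we obtain $\E(x,t)\le c^{1+2s}t^{-2s}$.

(ii) For $k\ge0$, choose $a_k$ with $\|a_k\|_W\le2^kt_0$ and $\|x-a_k\|_Z\le2\cdot2^{-2s'k}$. Put $a_{-1}=0$ and $u_k=a_k-a_{k-1}$. Then $x=\sum_{k\ge0}u_k$ in $Z$, and
\[
\|u_k\|_Z\le4\cdot2^{-2s'(k-1)},\qquad\|u_k\|_W\le2^{k+1}t_0 .
\]
Using $\theta=2s(1-\theta)$, we get
\[
\|u_k\|_{[\theta]}\le\|u_k\|_Z^{1-\theta}\|u_k\|_W^\theta\le C_0\,t_0^\theta\,2^{-2(s'-s)(1-\theta)k},
\]
where $C_0$ depends only on $s$ and $s'$. The series therefore converges absolutely in $[Z,W]_\theta$. Summing it, and using $p\theta=2s$, proves the claim.
\end{proof}

\end{document}
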